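\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{rul}{Rule}
\newtheorem*{defn}{Definition}

\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hg}{ht}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ext}{ext}

\title{Resolution of Singularities without Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Hauser and Schicho resolved singularities in characteristic zero by exhibiting a winning strategy for Dido, the player who chooses the centers in their resolution game. This strategy, like the other functorial algorithms with smooth centers, keeps records of the past. We show that in the games which come from varieties, Dido can win without any records.

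There is a rule, functorial for smooth morphisms, which assigns to an ideal on a smooth variety a smooth center, such that blowing up, taking the total transform and starting afresh always ends with a simple normal crossings divisor. The rule is not even told which divisors are exceptional. A second rule resolves ideals with control by centers inside the singular locus. Neither weighted blowups nor stacks are used.
\end{abstract}

\section*{Introduction}

{\small\it
Mephisto proposes a return match, on one condition: after each move, Dido has to drink from the river Lethe. She will see the board, but she will not know how it came about or what she had been planning. Dido studies the numbers written on the board, and accepts.
}\\

In \cite{HS}, Hauser and Schicho turned Hironaka's theorem \cite{Hi} into a game. Their main result says that Dido has a strict winning strategy, one whose centers always lie in the singular locus. It follows that every ideal with control, and so each of their gallimaufries, has a resolution. To follow this strategy, Dido has to remember the auxiliary games she has opened, the monomial factors she has split off, and the divisors that were present at various earlier moments.

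We prove that she can win by a strategy which sees only the current position and commutes with smooth morphisms. Throughout, a \emph{manifold} is a smooth separated scheme of finite type over a field of characteristic zero, not necessarily connected. An \emph{ideal with control} is a pair $G=(J,c)$ of an ideal and a positive integer. Its singular locus $\sing G$ is the set where $J$ has order at least $c$. If $\pi:W'\to W$ is the blowup of a smooth center in $\sing G$, with exceptional divisor $F$, the transform of $G$ is $G'=(I_F^{-c}J\OO_{W'},c)$.

\begin{main}\label{A}
Consider triples $P=(W,E,G)$ of a manifold, an effective divisor with simple normal crossings support, and an ideal with control. One can assign to each triple with $\sing G\ne\emptyset$ a non-empty smooth closed subvariety $Z(P)\subseteq\sing G$, transversal to $E$, with the following properties.
\begin{enumerate}
\item If $f$ is a smooth morphism to $W$ whose image meets $Z(P)$, then $Z(f^*P)=f^{-1}Z(P)$.
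\item If one repeatedly blows up $Z(P)$ and replaces $P$ by $(W',\pi^*E+F,G')$, the singular locus becomes empty after finitely many steps.
\end{enumerate}
\end{main}

For principalization, the divisor and the control can be dispensed with as well. Call an ideal \emph{final} if it defines a divisor with simple normal crossings support in which components that meet have different multiplicities.

\begin{main}\label{B}
Consider pairs $P=(W,I)$ of a manifold and a nowhere zero ideal. One can assign to each pair with $I$ not final a non-empty smooth closed subvariety $Z(P)$, contained in the locus where $I$ is not final, with the following properties.
\begin{enumerate}
\item If $f$ is a smooth morphism to $W$ whose image meets $Z(P)$, then $Z(f^*P)=f^{-1}Z(P)$.
\item If one repeatedly blows up $Z(P)$ and replaces $P$ by $(W',I\OO_{W'})$, the ideal becomes final after finitely many steps. At each step, the exceptional divisors created so far have simple normal crossings, and the center is transversal to them.
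\end{enumerate}
\end{main}

Thus the resolution of any intermediate total transform, regarded as a new problem, is the tail of the resolution of $I$. Both theorems are sharp in the following sense (Proposition~\ref{sharp}): Theorem~\ref{A} fails if the multiplicities of $E$ are erased, and the class of final ideals in Theorem~\ref{B} cannot be enlarged.

The multiplicities of the divisors grow under blowup, and we use them as a clock. This clock has two defects. First, a new divisor may meet another one of the same multiplicity, which can create a symmetry that blocks progress. Dido foresees such coincidences and avoids them by preparatory blowups.

Second, the clock can lie. Any ideal is allowed as input, including one that imitates the middle of a resolution at its general points and fails to do so at special points. Dido therefore fixes a list of thresholds once and for all, and begins anew whenever the multiplicities pass one of them. Points where the clock is ahead wait for the others, and meanwhile only resolve the closures of the centers that the others ask for. A Baire category argument provides thresholds which leave every input enough time to finish.

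The theorems concern positions given by actual ideals. We make no claim about the abstract game on graphs of \cite{HS}, where Mephisto may answer differently when a forgotten quest is opened again. Our thresholds are not explicit, and we obtain no bound for the number of blowups. Nor do we produce a single invariant which both selects the center and drops at every step.

Section~\ref{s:game} sets up the game without memory, and Section~\ref{s:alg} contains the algebra. Section~\ref{s:trans} turns the algebra into rules for six games which call each other. Section~\ref{s:win} shows that these rules win. Hironaka's theorem is not used.

\section*{Comparison with existing algorithms}

The algorithms of Villamayor \cite{V1} and Bierstone--Milman \cite{BM1} divide the exceptional divisors into groups, according to the moments at which the components of an invariant last dropped. Encinas and Hauser store such information in a mobile \cite{EH}. In the recursive formulations of W\l odarczyk \cite{Wl} and Koll\'ar \cite{Ko}, it lies in the ordering of the divisors and in the state of the recursion. In the games of Hauser--Schicho \cite{HS} and Schicho \cite{Sch}, it lies in the auxiliary games that are kept open.

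Some such device is generally regarded as unavoidable. No functorial rule resolves all varieties by one smooth blowup at a time if it sees only the strict transform; see \cite[Claim 3.6.3]{Ko} and the discussions in \cite{ATW,AT,Te}. Abramovich--Temkin--W\l odarczyk \cite{ATW} and McQuillan \cite{McQ} removed the history by passing to weighted blowups of stacks; see \cite{ABQTW,Br} for later developments. Their algorithms are explicit and have a strictly decreasing invariant. Theorem~\ref{B} removes the history while keeping ordinary blowups of varieties. It is consistent with the impossibility results because it uses the total transform. As far as we know, no rule of this kind was known.

Many ingredients are borrowed. Companion ideals and the counting of old divisors come from \cite{V1,BM1,EH}, the use of logarithmic derivatives from \cite{BM2}, and the comparison of hypersurfaces of maximal contact by automorphisms from \cite{Wl}. Gallimaufries, zooms and much of the vocabulary are adapted from \cite{HS}. The presentation of the multiplicity by a finite projection is due to Villamayor \cite{V2}. Resolution preserving the simple normal crossings locus goes back to Szab\'o \cite{Sz}, and we use the cleaning blowups of \cite{BM3,BDMV}. Resolving a prospective center by induction on its dimension is a device found in \cite{CJS}. What we add is the clock, a monomial endgame which keeps the multiplicities apart, and the restart argument.

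%-------------------------------------------------
\section{Lethe}\label{s:game}

Unless stated otherwise, the ground field $k$ is algebraically closed and points are closed points. A smooth subvariety $Z$ is \emph{transversal} to a simple normal crossings divisor if locally both are defined by coordinates of one system. Equivalently, at each point of $Z$, the equations of those components through the point which do not locally contain $Z$ have independent differentials on $Z$.

\paragraph{Habitats.}
A \emph{habitat} $(W,I,E)$ consists of a manifold $W$, a nowhere zero ideal $I$, the \emph{clock}, and a reduced simple normal crossings divisor $E$. We identify $E$ with the set of its components, the \emph{jibs}. The \emph{weight} of a jib $H$ is $\wt(H)=\ord_HI$. We require that weights are positive, and that jibs which meet have different weights. The \emph{height} $\hg(p)$ is the largest weight of a jib through $p$, or $0$ if there is none. It is upper semicontinuous.

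\paragraph{Prices.}
The \emph{price} of an irreducible smooth subvariety $Z$ is
\[\pr(Z)=\ord_ZI+\varepsilon(Z).\]
There are two versions of the game, which we treat simultaneously. In version~A, $\varepsilon(Z)=1$ always. In version~B, $\varepsilon(Z)=1$ if, at the generic point of $Z$, the clock is trivial or a power of the ideal of a smooth hypersurface, and $\varepsilon(Z)=0$ otherwise.\footnote{The exception only keeps the clock from stalling. It does not occur for the centers of Theorem~\ref{B}.} In both versions, prices are determined at the generic point and are compatible with smooth morphisms. Moreover,
\begin{equation}\label{price}
\pr(Z)\ge1,\qquad \pr(Z)>\wt(H)\quad\text{for every jib }H\supseteq Z.
\end{equation}

\paragraph{Blowups.}
A center $Z$ is \emph{legal} if it is closed, smooth and transversal to $E$, and if no component $Z_0$ of $Z$ meets a jib of weight $\pr(Z_0)$. Its blowup carries a new habitat. The jibs are the strict transforms of the old ones and the components of the exceptional divisor $F$. The clock is $I\OO_{W'}$, multiplied by $I_F^{\varepsilon(Z_0)}$ over each $Z_0$. So the jib over $Z_0$ has weight $\pr(Z_0)$.\footnote{If $Z_0$ is itself a jib, its strict transform is empty, and it is replaced by a new, heavier jib.} For $N\subseteq E$, we write $N'$ for the strict transforms of the jibs in $N$ together with the components of $F$.

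\begin{lem}\label{height}
Under a legal blowup, $\hg(p')\ge\hg(\pi(p'))$. If $\hg\ge h$ on the center, then $\hg>h$ on $F$.

Suppose that $Z$ is legal for a subset $N\subseteq E$, and that each remaining jib contains all components of $Z$ which it meets. Then $Z$ is legal for $E$.
\end{lem}

\begin{proof}
A jib through $\pi(p')$ either contains the center locally and is lighter than the new jib, or its strict transform contains $p'$. The other assertions follow from \eqref{price} and the criterion for transversality.
\end{proof}

\paragraph{Quests and rules.}
A \emph{quest} is a class of \emph{positions}. A position $P$ consists of a habitat and some further data, and has a closed \emph{singular locus} $X(P)$. Positions can be pulled back by smooth morphisms and transformed along legal centers in $X(P)$. Pullback commutes with singular loci and with transforms.

A \emph{rule} assigns to each position with $X(P)\neq\emptyset$ a non-empty legal center $Z(P)\subseteq X(P)$ of pure codimension, such that for smooth $f$
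\begin{equation}\label{loc}
Z(f^*P)=f^{-1}Z(P)\quad\text{whenever }f^{-1}Z(P)\ne\emptyset.
\end{equation}
In particular, only a neighborhood of $X(P)$ matters. Iterating the rule gives the \emph{play} from $P$. The rule \emph{wins} on $P$ if the play is finite.

\begin{lem}\label{open}
If a rule wins on $P$, the play also ends when the position is replaced by an open part of it after each move.
\end{lem}

\begin{proof}
Let $P_0,\dots,P_n$ be the original play, and let $Q$ be an open part of $P_i$ with $X(Q)\neq\emptyset$. Some center $Z(P_j)$ with $j\ge i$ meets the preimage of $Q$. For the first such $j$, condition \eqref{loc} shows that the successor of $Q$ is an open part of $P_{j+1}$.
\end{proof}

\paragraph{Calls.}
Most of our rules delegate the choice of the center. Let $\varphi$ be an upper semicontinuous function on $X(P)$, compatible with smooth morphisms. A \emph{call} for $\varphi$ is a position $Q$, usually of another quest, defined on an \'etale cover $\tilde W$ of a neighborhood of the maximum locus of $\varphi$. We require that:
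\begin{itemize}
\item $Q$ has the same clock as $P$, and $X(Q)$ is the preimage of the maximum locus;
\item legal centers in $X(Q)$ are legal for $P|_{\tilde W}$;
\item near $X(Q)$, the position $Q$ is determined by $P$, compatibly with smooth morphisms.
\end{itemize}
Given a rule for $Q$, apply \eqref{loc} to the two projections of $\tilde W\times_W\tilde W$. It follows that $Z(Q)$ descends to a center in $W$, which is independent of $\tilde W$. This center again satisfies \eqref{loc}, because a smooth morphism whose image meets it preserves $\max\varphi$.

The call is \emph{stable} if the following holds after blowing up any legal center in $X(Q)$: the function $\varphi$ does not exceed its former maximum, it attains this value exactly on $X(Q')$, and there $Q'$ is the position called by $P'$. Dido forgets $Q$ after her move, but stability makes her call $Q'$ next. Hence, \emph{if the call is stable and the rule for $Q$ wins, then $\max\varphi$ drops, or the singular locus disappears, after finitely many moves}.

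%-------------------------------------------------
\section{Gallimaufry}\label{s:alg}

Dido has to recompute all auxiliary ideals in each round. We therefore need an equivalence relation under which the recomputed ideals agree with the transforms of the old ones. The clock plays no role in this section.

\subsection{Boxes.}

For $G=(J,c)$, put $\ord_pG=\ord_pJ/c$. The sum of $(J_1,c_1)$ and $(J_2,c_2)$ is $(J_1^{c_2}+J_2^{c_1},c_1c_2)$. Let $\Delta J$ be generated by $J$ and its derivatives along vector fields \emph{tangent to all jibs}, and set
\[DG=\sum_{0\le j<c}(\Delta^jJ,\,c-j).\]
An \emph{arc} at $p$ is a local $k$-homomorphism $\gamma:\widehat\OO_{W,p}\to k[[\tau^{1/l}]]$ for some $l$, written $f\mapsto f(\gamma)$. With $\val$ the order in $\tau$, put
\[v_G(\gamma)=\min_{f\in J}\val f(\gamma)/c,\qquad \delta_G=v_{DG}.\]
By the valuative criterion for integral dependence \cite{HuS}, the inequality $v_{(J_1,c_1)}\ge v_{(J_2,c_2)}$ holds at $p$ if and only if $J_1^{c_2}$ is integral over $J_2^{c_1}$ at $p$. So it spreads to a neighborhood, and it survives pullback and extension of the ground field. By $\tau$-adic approximation, it suffices to check it on arcs not contained in $E$.

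\begin{defn}
Two ideals with control are \emph{equivalent} at $p$, written $G_1\sim G_2$, if $\delta_{G_1}=\delta_{G_2}$ on all arcs at $p$.
\end{defn}

Choose coordinates $x_i$ at $p$ which include equations of the jibs through $p$. For rational $\lambda>0$, the \emph{box} of level $\lambda$ around $\gamma$ consists of the arcs $\eta$ with
\[x_i(\eta)=x_i(\gamma)+e_i\tau^\lambda u_i,\qquad\val u_i\ge0,\]
where $e_i=x_i(\gamma)$ if $x_i$ defines a jib, and $e_i=1$ otherwise. The boxes of level $\lambda$ partition the arcs and do not depend on the coordinates. The equation of a jib has constant valuation on a box. Let $D^\alpha$ be $\partial^\alpha/\partial x^\alpha$ multiplied on the left by $x_i^{\alpha_i}$ for all jib coordinates $x_i$. Taylor's formula reads
\begin{equation}\label{taylor}
f(\eta)=\sum_\alpha\frac1{\alpha!}\,D^\alpha f(\gamma)\,\tau^{|\alpha|\lambda}u^\alpha .
\end{equation}

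\begin{lem}\label{box}
We have $\delta_G(\gamma)\ge\lambda$ if and only if $v_G\ge\lambda$ on the box of level $\lambda$ around $\gamma$. Consequently, on a union of boxes of level $\lambda$, the inequality $v_G\ge\lambda$ holds everywhere if and only if $\delta_G\ge\lambda$ does.
\end{lem}

\begin{proof}
By \eqref{taylor}, the minimum of $\val f$ on the box is $\min_\alpha(\val D^\alpha f(\gamma)+|\alpha|\lambda)$. It is attained for general constant $u$. The terms with $|\alpha|\ge c$ are at least $c\lambda$, and the $D^\alpha f$ with $f\in J$ and $|\alpha|\le j$ generate $\Delta^jJ$.
\end{proof}

It follows that $G\sim DG$, and that $\delta_{G_1+G_2}=\min(\delta_{G_1},\delta_{G_2})$. If some jibs are dropped, the new boxes are unions of old ones. So $\delta_G$ can only decrease, and equivalent ideals stay equivalent.

\begin{defn}
Let $p\in\sing G$. If $J=0$ at $p$, set $\nu=\infty$. Otherwise write $J=MR$, where $M=\prod I_H^{ca_H}$ is the largest monomial in the jibs through $p$ which divides $J$. The $a_H$ are the \emph{exponents}, and $\nu=\ord_pR/c$ is the \emph{residual order}. The \emph{monomial part} of $G$ is $G^{\rm m}=(M,c)$. For $0<\nu<\infty$, the \emph{companion} is
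\[G^+=(R,c\nu)+(M,c-c\nu),\]
where the second summand is omitted if $\nu\ge1$.
\end{defn}

Note that $v_{G^{\rm m}}\le v_G$ and $v_{G^+}\le v_G$.

\begin{lem}\label{inv}
The class of $G$ at $p$ determines whether $p$ is singular. If it is, the class determines $\nu$, the $a_H$, and the classes of $G^{\rm m}$ and $G^+$. It also determines the class of $G'$ at all points above $p$, for any transversal center in the singular locus.
\end{lem}

\begin{proof}
The order of $G$ is the minimum of $v_G$ on arcs with all $\val x_i\ge1$. We always have $\ord_pDG\le\ord_pG$. Equality holds if $\ord_pG\ge1$, since $\ord\Delta^jJ\ge\ord J-j$. The exponent $a_H$ is the largest $a$ with $v_G\ge a\val x_H$, where $x_H$ defines $H$. It is the same for $G$ and $DG$, because our vector fields are tangent to $H$. This settles everything except $G^+$ and $G'$.

Take a box of level $\lambda$ not contained in $E$. On it, $\mu=\sum a_H\val x_H$ is constant. Put $\Lambda=\mu+\nu\lambda$. Then $v_{G^+}\ge\lambda$ on the box if and only if $\Lambda\ge\lambda$ and $v_G\ge\Lambda$ on the box. If $\Lambda\ge\lambda$, the box is a union of boxes of level $\Lambda$. By Lemma~\ref{box}, the condition depends only on $\delta_G$.

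For the transform, choose coordinates defining the center and the jibs, and work in the chart where $F=\{x_1=0\}$. Take a box of level $\lambda$ in $W'$ not contained in $E'$, and put $\Lambda=\lambda+\val x_1$. Move an arc of its image in $W$ within a box of level $\Lambda$. This changes the coordinates $x_i/x_1$ and $x_j$ of the chart by terms of valuation at least $\lambda$. It multiplies $x_1$ and the other jib coordinates of the chart by factors $1+O(\tau^\lambda)$. So the image is a union of boxes of level $\Lambda$. Now $v_{G'}\ge\lambda$ on the box means that $v_G\ge\Lambda$ on its image, and Lemma~\ref{box} applies again.
\end{proof}

\subsection{Zooms.}

\begin{defn}
A pair $(G,r)$ is a \emph{gallimaufry at} $p\in\sing G$ if, on an \'etale neighborhood of $p$, there are coordinates $z_1,\dots,z_r,x_1,x_2,\dots$ such that the jibs through $p$ are defined by some of the $x_j$, and $\val z_i\ge\delta_G$ for all $i$. The subvariety $V=\{z=0\}$ is a \emph{zoom}. A \emph{gallimaufry} is a pair which has this property at all singular points.\footnote{This is a logarithmic variant of the notion in \cite{HS}. We record the codimension of the zoom because it is preserved by smooth morphisms. Every $(G,0)$ is a gallimaufry.}

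A set of jibs $N\subseteq E$ is \emph{free} for $(G,r)$ at $p$ if $(G,r+1)$ is a gallimaufry at $p$ when only the jibs in $N$ are kept. A gallimaufry is \emph{tight} if the empty set is free at all singular points.
\end{defn}

Being a gallimaufry is an open condition on $\sing G$. It persists when jibs are dropped or a summand is added to $G$.

\'Etale locally, the coordinates $x$ define a retraction $\rho:W\to V$. We give $V$ the induced jibs. For an ideal with control $C$ on $V$, put $\ext C=((z),1)+\rho^*C$. Then
\begin{equation}\label{ext}
\delta_{\ext C}(\gamma)=\min\{\val z_1(\gamma),\dots,\val z_r(\gamma),\delta_C(\rho\gamma)\}.
\end{equation}
We call $C$ a \emph{coefficient ideal} of $G$ if $G\sim\ext C$. By \eqref{ext}, its class on $V$ is unique. The restriction $DG|_V$ is a coefficient ideal. Indeed, if all $\val z_i(\gamma)\ge\lambda$, then $\gamma$ and $\rho\gamma$ lie in the same box of level $\lambda$, and the condition $\delta_G\ge\lambda$ depends only on this box.

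For a gallimaufry, $\nu$ and $a_H$ will denote the residual order and the exponents of a coefficient ideal $C$, and we put $G^+=\ext C^+$ and $G^{\rm m}=\ext C^{\rm m}$, with the same $r$. The \emph{stratum} of $p$ is the intersection of $V$ with all jibs through $p$.

\begin{prop}\label{zoom}
Let $(G,r)$ be a gallimaufry, with zoom $V$ and coefficient ideal $C=(A,b)$ at a singular point $p$.
\begin{enumerate}
\item The numbers $\nu$, $a_H$ and the classes of $G^+$, $G^{\rm m}$ do not depend on the zoom.
\item The set $E$ is free at $p$ if and only if the restriction of $A$ to the stratum has order $b$.
\item The transform under a transversal center in $\sing G$ is a gallimaufry, with zoom the strict transform $V'$ and coefficient ideal $C'$. If $N$ is free at $p$, then $N'$ is free at all singular points above $p$.
\item The function $\nu$ is upper semicontinuous. If $0<\nu(p)<\infty$, then $G^+$ is tight, its singular locus near $p$ is $\{\nu=\nu(p)\}$, and it is the companion at all these points. After blowing up a transversal center in $\sing G^+$, we have $\nu\le\nu(p)$, with equality exactly on $\sing (G^+)'$, and there $(G')^+\sim(G^+)'$.
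\end{enumerate}
All these notions are compatible with smooth morphisms.
\end{prop}

\begin{proof}
1. Let $z$ and $\tilde z$ define two zooms. By a general choice, we can complete both with the same coordinates $x$. Let $\psi$ be the formal automorphism with $\tilde z\circ\psi=z$ and $x\circ\psi=x$. It fixes the jibs and maps $V$ to $\tilde V$.

Let $B$ be any ideal with control such that $\delta_B\le\delta_G$. If $\delta_B(\gamma)\ge\lambda$, then $z(\gamma)$ and $\tilde z(\gamma)$ have valuation at least $\lambda$, so $\psi^{\pm1}\gamma$ lie in the box of level $\lambda$ around $\gamma$. Hence $\psi$ preserves the class of $B$. For $B=G$, this shows that $\psi$ identifies the two coefficient classes. By Lemma~\ref{inv}, whose proof takes place in the completed local ring, $\nu$ and the $a_H$ agree, and $\psi$ carries the $G^+$ and $G^{\rm m}$ of one zoom to those of the other. Now take $B=G^+$ and $B=G^{\rm m}$.

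2. If the order is $b$, some $g\in\Delta^{b-1}A$ has order one on the stratum, and $\val g\ge\delta_C$. So $\rho^*g$ can be added to $z$. Conversely, among $r+1$ functions defining a zoom, one has non-zero differential on the stratum in $V$. Hence $\delta_C\le1$ on a general linear arc in the stratum. So some $\Delta^jA$ has order at most $b-j$ on the stratum. As our vector fields are tangent to the stratum, $A$ has order at most $b$ on it. It has order at least $b$ because $p$ is singular.

3. The center lies in $V$, so we may choose $x$ such that it is a coordinate subspace. By Lemma~\ref{inv}, $G'\sim(\ext C)'$. The latter has no singular points outside $V'$, and equals $\ext C'$ along $V'$. The assertion on $N$ is the same statement for $(G,r+1)$ and the jibs $N$.

4. Write $A=MR$ and $o=\ord_pR$. Near $p$, the order of $R$ is at most $o$. So $\sing C^+$ consists of the points of $\sing C$ where this order is $o$. There $C^+$ has order one, and tightness follows from~2, applied without jibs. After the blowup, $A'=M'R'$, where $R'=I_F^{-o}R\OO_{V'}$ and $M'=I_F^{o-b}M\OO_{V'}$. No jib divides $R'$, and its order is at most $o$, as one sees by restricting to the fibers of $F$. The assertions follow.

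Zooms and coefficient ideals pull back under smooth morphisms. By~2 and induction on $r$, their existence can also be tested after such a pullback.
\end{proof}

\subsection{Multiplicities.}

Let $Y\subseteq W$ be closed, reduced and of pure codimension, with multiplicity at most $m$ everywhere, where $m\ge2$. Let $X$ be the set of its $m$-fold points. We say that $N\subseteq E$ is \emph{free} at $p\in X$ if there are coordinates $(x_1,\dots,x_e,y)$, with $e=\dim_pY$, such that $\ker dx$ meets the tangent cone of $Y$ only in $0$, and the jibs of $N$ through $p$ are defined by some of the $x_i$. Equivalently, the tangent spaces of these jibs intersect the tangent cone in the expected dimension. The empty set is always free.

The next proposition is a form of Villamayor's presentation of the multiplicity \cite{V2}. We include a proof because we need uniqueness for our equivalence relation.

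\begin{prop}\label{mult}
Let $N$ be free at $p$, and keep only the jibs in $N$. Then $N$ is free at nearby points of $X$, and \'etale locally there is an ideal with control $B$ with $\sing B=X$, whose class is determined by $(Y,N)$, compatibly with smooth morphisms. After blowing up a transversal center in $X$, the strict transform $Y'$ has multiplicity at most $m$, its $m$-fold locus is $\sing B'$, the set $N'$ is free there, and $B'$ represents the class determined by $(Y',N')$.
\end{prop}

\begin{proof}
\emph{Construction.} \'Etale locally we may assume that $W=S\times\mathbb A^{n-e}$ with coordinates $(x,y)$, that $Y$ is finite of degree $m$ over $S$, and that $p$ is alone in its fiber. For a linear form $\ell$ in $y$, let $\chi_\ell$ be the characteristic polynomial of $\ell|_Y$ over $S$. Its coefficients are regular since $S$ is normal. Put $f_\ell=\chi_\ell(\ell(y))$, and let $B$ be the ideal of all $f_\ell$, with control $m$. For an arc $\eta$,
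\begin{equation}\label{norm}
f_\ell(\eta)=\prod_\zeta\ell\big(y(\eta)-y(\zeta)\big),
\end{equation}
where $\zeta$ runs, with multiplicities, through the $m$ arcs in $Y$ with $x(\zeta)=x(\eta)$.

Let $q\in Y$ lie over $s\in S$. By Zariski's formula \cite[Ch.~VIII, Thm.~24]{ZS}, the multiplicities of the ideal $\mathfrak m_s\OO_Y$ at the points over $s$ add up to $m$. By Rees' theorem \cite{HuS}, its multiplicity at $q$ equals that of $Y$ if and only if $\mathfrak m_q$ is integral over it. So $Y$ has multiplicity at most $m$ at $q$, with equality if and only if $q$ is alone in its fiber and all $\ell(y)-\ell(y(q))$ are integral over $\mathfrak m_s\OO_Y$. After translating $y(q)$ to $0$, this says that the $i$-th coefficient of each $\chi_\ell$ lies in $\mathfrak m_s^i$, that is, $q\in\sing B$. The same coordinates then show that $N$ is free at $q$.

\emph{Transforms.} Replacing $y_i$ by $y_i-\mathrm{trace}(y_i)/m$ does not change the $f_\ell$, and makes $y$ vanish on $X$. We may thus assume that the center is $\{y=0,\ x_1=\dots=x_j=0\}$. By the above, the $y_i$ are integral over $(x_1,\dots,x_j)\OO_Y$. Hence $Y'$ and $\sing B'$ lie in the charts of $x_1,\dots,x_j$, and $Y'$ is finite of degree $m$ over the blowup of $S$. In the chart of $x_1$, the construction with the coordinates $y/x_1$ yields the functions $f_\ell/x_1^m$. So it yields $B'$, and the preceding paragraph applies to $Y'$.

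\emph{Uniqueness.} We record two consequences of \eqref{norm}.

(i) We have $v_B\ge\lambda$ on a box of level $\lambda$ if and only if the box contains every arc of $Y$ that shares its $x$-coordinates with an arc of the box. Sufficiency is clear. For necessity, move $y(\eta)$ by a general multiple of $\tau^\lambda$ and take $\ell$ general. Then every factor in \eqref{norm} has valuation at most $\lambda$, with equality only if $\zeta$ is in the box.

(ii) Every common zero $(a,b)$ of the initial forms of the $f_\ell$ lies in the tangent cone of $Y$. Indeed, the arcs of $Y$ over $x=a\tau$ have $y=b_i\tau+\cdots$, and the initial form takes the value $\prod_i\ell(b-b_i)$ at $(a,b)$. If this vanishes for all $\ell$, then $b$ is one of the $b_i$.

Let $(\tilde x,\tilde y)$ be a second system, giving $\tilde B$. Consider a box of level $\lambda$, not contained in a jib, on which $v_B\ge\lambda$. Suppose that $v_{\tilde B}\ge\lambda$ fails on it. By (i), there are $\eta$ in the box and $\zeta$ in $Y$ outside the box with $\tilde x(\zeta)=\tilde x(\eta)$. A jib coordinate $x_i$ is a unit $g_i$ times some $\tilde x_j$, so
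\begin{equation}\label{unit}
x_i(\zeta)/x_i(\eta)=g_i(\zeta)/g_i(\eta).
\end{equation}
Hence $\zeta$ and $\eta$ lie in a common box of positive level. Let $\mu<\lambda$ be the largest such level, and expand $\zeta$ around $\eta$ with parameters $u$ as in \eqref{taylor}. Let $\bar u\ne0$ be the constant term of $u$, and let $u^\circ$ be $\bar u$ with its jib entries replaced by zero.

Since $\delta_B(\eta)>\mu$, the coefficient of $\tau^{m\mu}$ in $f_\ell(\zeta)=0$ is the initial form of $f_\ell$ evaluated at $u^\circ$. By (ii), $u^\circ$ is in the tangent cone. The coefficient of $\tau^\mu$ in $\tilde x(\zeta)-\tilde x(\eta)=0$ is $d\tilde x(u^\circ)$. Therefore $u^\circ=0$. Then all coordinates of $\zeta$ and $\eta$ differ by terms of valuation greater than $\mu$, and \eqref{unit} shows that the jib entries of $\bar u$ vanish too. This is a contradiction. By Lemma~\ref{box} and symmetry, $B\sim\tilde B$.

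For a smooth morphism, pull back $(x,y)$ and add fiber coordinates to $x$.
\end{proof}

%-------------------------------------------------
\section{Transcription}\label{s:trans}

We now define six quests. Gallimaufries are taken up to equivalence. Subvarieties are closed, reduced and of pure codimension, and are replaced by their strict transforms.
\begin{itemize}
\item The \emph{order quest}: all gallimaufries, with $X=\sing G$.
\item The \emph{tight quest}: the same, for tight gallimaufries.
\item The \emph{endgame}: the same, for gallimaufries with $\nu=0$ everywhere or $\nu=\infty$ everywhere.
\item The \emph{freeness quest}: gallimaufries with control one. Here $X$ is the set of points of $\sing G$ where $E$ is not free.
\item The \emph{multiplicity quest}: pairs $(Y,m)$ as in Proposition~\ref{mult}, with $X$ the $m$-fold locus.
\item The \emph{subvariety quest}: subvarieties $Y$, with $X=Y$.
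\end{itemize}
The rules depend on a parameter $\theta=(\theta_0,\theta_1,\dots)$, a sequence of sets of non-negative integers. Only Rule~\ref{r:restart} consults $\theta_0$. Every call is answered by the rule with the shifted parameter $(\theta_1,\theta_2,\dots)$. Lemma~\ref{grade} will show that this recursion is well founded.

\paragraph{The endgame.}
A set $K$ of jibs through a singular point $p$ is \emph{critical} if $\nu=\infty$, or if $\nu=0$ and $\sum_{H\in K}a_H\ge1$. Then $Z_K=V\cap\bigcap_{H\in K}H$ is smooth and transversal. Near $p$ it equals $\sing G\cap\bigcap_{H\in K}H$, so it does not depend on the zoom. The \emph{word} of $K$ is the list of its weights in increasing order, followed by $\infty$.

\begin{rul}\label{r:end}
Let $K(p)$ be the critical set at $p$ with the lexicographically largest word. Form the \emph{chain} $K(p)=L_0\subset L_1\subset\cdots$, where $L_{i+1}$ is obtained by adding to $L_i$ the jib through $p$ of weight $\pr(Z_{L_i})$, as long as there is one. Let $L(p)$ be the last set. The center is the maximum locus of the pair (word of $K(p)$, cardinality of $L(p)$), ordered lexicographically.
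\end{rul}

By \eqref{price}, each added jib is heavier than all earlier ones, so the chain stops. A singular point $q$ near $p$ lies on a subset of the jibs through $p$, with the same exponents. So the word does not increase, and it is the same exactly on $Z_{K(p)}$. There the chain of $q$ is an initial part of the chain of $p$. Hence the center is closed, and equals $Z_{L(p)}$ near each of its points $p$. It has pure codimension, it is legal because the chain has stopped, and \eqref{loc} holds.

\paragraph{The order quest.}

\begin{rul}\label{r:order}
Take $\varphi=\nu$. If its maximum is $0$ or $\infty$, call the endgame near the maximum locus. Otherwise call the tight quest for $G^+$.
\end{rul}

These calls are stable by Proposition~\ref{zoom}.

\paragraph{The freeness quest.}
For control one we have $DG=G$, so there is a coefficient ideal $(MR,1)$, and $\nu$ is an integer or $\infty$. By Proposition~\ref{zoom}, a point of $\sing G$ lies outside $X$ if and only if $M$ is trivial and $R$ has order one on the stratum.

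\begin{rul}\label{r:free}
Use the first case that applies.
\begin{enumerate}
\item If $\max\nu\ge2$, make the call of Rule~\ref{r:order}.
\item Suppose there are points with $\nu=1$ at which $E$ is not free for $G^+$. Let $t$ be the least weight of a jib through such a point, and let $H$ be the union of the jibs of weight $t$. Call the freeness quest for $(G^++(I_H,1),\,r+1)$, with the jibs $E\setminus H$.
\item Otherwise, call the endgame for $G^{\rm m}$.
\end{enumerate}
\end{rul}

In case~2, the points in question form a closed subset of $X$. Each of them lies on a jib, since $G^+$ is tight. The called gallimaufry has zoom $V\cap H$ and coefficient ideal $(R|_{V\cap H},1)$, and the strata are unchanged. So its locus $X$ consists exactly of the points in question that lie on $H$. Centers in this locus are legal for $E$ by Lemma~\ref{height}, and they create jibs of weight greater than $t$. By Proposition~\ref{zoom} the call is stable, with $\varphi$ ordering these points by decreasing least weight.

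In case~3, $R$ is everywhere trivial or of order one on the stratum, so $X=\sing G^{\rm m}$. The centers of Rule~\ref{r:end} are defined in $V$ by jib coordinates alone. Their blowups therefore replace $R$ by its pullback, which has the same property. So this call is stable for the centers that are actually chosen, which is all we need.

\paragraph{The subvariety quest.}
Let $Y$ have codimension $\kappa$. If $Y$ is smooth, we work near each of its components separately, and drop the jibs containing that component. This is harmless by Lemma~\ref{height}. The \emph{rank} at $p$ is then the largest $r$ for which $((I_Y,1),r)$ is a gallimaufry at $p$. Since $I_Y$ is integrally closed, the rank equals $\kappa$ exactly where $Y$ is transversal.

\begin{rul}\label{r:sub}
Use the first case that applies.
\begin{enumerate}
\item If the maximal multiplicity $m$ is at least $2$, call the multiplicity quest for $(Y,m)$.
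\item If the minimal rank $r$ is less than $\kappa$, call the freeness quest for $((I_Y,1),r)$.
\item Otherwise, call the endgame for $((I_Y,1),\kappa)$, which has $\nu=\infty$.
\end{enumerate}
\end{rul}

These calls are stable by Propositions~\ref{zoom} and~\ref{mult}, because $(I_Y,1)'=(I_{Y'},1)$ for smooth $Y$. In case~3, $K(p)$ is empty, and $L(p)$ is empty exactly where $Y$ is legal. Thus:
\begin{quote}
$(*)$\quad If $Y$ is a legal center, Rule~\ref{r:sub} chooses $Y$. Otherwise its center is nowhere dense in $Y$, and avoids every open set on which $Y$ is legal.
\end{quote}

\paragraph{The tight quest and the multiplicity quest.}
These two are treated together. In both, freeness is an open condition on $X$, the empty set is free, subsets of free sets are free, and $N'$ is free if $N$ is. Where $N$ is free, there is a canonical gallimaufry $B_N$ for the jibs $N$, which has singular locus $X$ and commutes with transforms. It is $(G,r+1)$ in the tight quest, and $(B,0)$ in the multiplicity quest.

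For an integer $T\ge-1$, let $E_{>T}$ be the set of jibs of weight greater than $T$, and call the other jibs \emph{old}. A position is \emph{$T$-ripe} if, at all singular points, the height exceeds $T$ and $E_{>T}$ is free. By \eqref{price}, a legal center in such a position creates no old jibs. So the transform is again $T$-ripe.

On $T$-ripe positions we define an auxiliary rule $\mathcal R_T$. Let $\varphi(p)$ be the number of old jibs through $p$. Near a point $p$ of the maximum locus, call the order quest for
\[B_{E_{>T}}+\sum_{H\ni p\ \text{old}}(I_H,1),\]
with the jibs $E_{>T}$. By Lemma~\ref{height} this is a call. It is stable because the transform of $(I_H,1)$ defines the strict transform of $H$.

\begin{rul}\label{r:restart}
The \emph{threshold} of a point is the largest element of $\theta_0\cup\{-1\}$ which is smaller than its height. Let $T$ be the least threshold on $X$, and let $U\subseteq X$ be the open subset where it is attained. Define a subvariety $Y_1\subseteq X$ as follows.
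\begin{enumerate}
\item Suppose that $E_{>T}$ is not free at some points of $U$. Let $\Sigma$ be the set of those among them which have the least height. Let $Y_1$ be the closure of the union of the components of $\Sigma$ of least codimension.
\item Otherwise, the position is $T$-ripe on $W^\circ=W\setminus(X\setminus U)$. Let $Y_1$ be the closure of the center which $\mathcal R_T$ chooses on $W^\circ$.
\end{enumerate}
Take the center which Rule~\ref{r:sub}, with the shifted parameter, assigns to $Y_1$.
\end{rul}

We count this use of Rule~\ref{r:sub} as a call as well. To check \eqref{loc}, let $f$ be a smooth morphism whose image meets the center. The image is open, so it meets the dense subset of $Y_1$ whose closure was taken. Hence $T$, the case, and in case~1 the least height and the least codimension, are the same for the pullback. So $Y_1$ is replaced by $f^{-1}Y_1$, and \eqref{loc} follows from the same property of Rule~\ref{r:sub}.

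\paragraph{Grades.}
A \emph{descendant} of a position is obtained from it by finitely many \'etale pullbacks and transforms along arbitrary legal centers in the singular locus. The \emph{size} of a position is the largest dimension of the singular locus of a descendant. Denote the subvariety, tight, order, multiplicity and freeness quests by $\mathsf S,\mathsf T_d,\mathsf O_d,\mathsf M,\mathsf F_d$, where $d=\dim W-r$. Order these symbols by
\[\mathsf S<\mathsf T_0<\mathsf O_0<\mathsf T_1<\mathsf O_1<\dots<\mathsf M<\mathsf F_0<\mathsf F_1<\cdots.\]
The \emph{grade} of a position with $X\neq\emptyset$ is the pair (size, symbol). Grades are well ordered lexicographically, and they do not increase on passing to descendants.

\begin{lem}\label{grade}
Every call leads to the endgame or to a position of smaller grade. Hence Rules~\ref{r:end}--\ref{r:restart} are well defined, and each move involves only finitely many calls.
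\end{lem}

\begin{proof}
Consider a call which does not lead to the endgame. The singular locus of any descendant of the called position lies in that of the corresponding descendant of the caller. For $Y_1$ this holds because singular loci are closed, and in the other cases it follows from stability. So the size does not increase.

The symbol drops, except in cases~1 and~2 of Rule~\ref{r:sub}. There the caller has size $\dim Y$. The singular locus of any descendant of the called position is nowhere dense in the corresponding transform of $Y$, so the size drops.
\end{proof}

%-------------------------------------------------
\section{A Winning Strategy}\label{s:win}

The extra jibs in the chain of Rule~\ref{r:end} can increase the exponents, so the usual argument for the monomial case does not apply.

\begin{lem}[Endgame]\label{endgame}
Rule~\ref{r:end} always wins.
\end{lem}

\begin{proof}
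Let $\nu=0$, and write $K=K(p)$ and $L=L(p)$. For $H\in K$, the set $L\setminus\{H\}$ has a larger word than $K$, so it is not critical. The exponent of the new jib therefore satisfies
\begin{equation}\label{drop}
a_F=\sum_{\tilde H\in L}a_{\tilde H}-1<a_H\qquad\text{for all }H\in K.
\end{equation}

Now allow both values of $\nu$. A \emph{face} is a connected closed subvariety which is locally of the form $Z_K$ with $K$ critical. A position has finitely many faces, and the center is a union of faces. A face not contained in the center survives as its strict transform. All other faces of the transform lie in $F$. To each of them we assign as parent the smallest face containing its image, which lies in the center.

Suppose the play is infinite. By K\"onig's lemma, there is an infinite sequence of faces, each the parent of the next. Let $S_i$ be the set of jibs containing the $i$-th face, where jibs are identified with their strict transforms. Let $K^i\subseteq L^i\subseteq S_i$ be the sets chosen when this face lies in the center. The strict transforms of the jibs in $L^i$ have no common point on $V'$. So $S_{i+1}$ arises from $S_i$ by adding one new jib and deleting some jibs, at least one of them from $L^i$.

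Call a jib \emph{eternal} if it belongs to all $S_i$ with $i$ large. There are at most $\dim W$ of these. Each step deletes a jib lighter than the new one. By induction on $w$, only finitely many jibs of weight at most $w$ occur in the sequence. So, for fixed $w$ and large $i$, all jibs in $S_i$ of weight at most $w$ are eternal.

We claim that $K^i$ consists of eternal jibs for infinitely many $i$. If $\nu=\infty$, then $K^i$ is empty. If $\nu=0$, the exponents have a common denominator and are bounded by \eqref{drop}. Let $a$ be the largest exponent taken by infinitely many of the new jibs. For large $i$, all jibs in $S_i$ with exponent greater than $a$ are eternal. The claim follows from \eqref{drop}, applied at the steps which create the exponent $a$.

Hence some set $L$ of eternal jibs occurs in the chain for infinitely many $i$. Choose $L$ maximal. Consider the face $Z_L$ containing the current member of our sequence. It is never contained in a center, since otherwise a jib of $L$ would be deleted. So its generic point is not modified, and its price is a constant $w$. For the same reason $L\ne L^i$, so whenever $L$ occurs, the chain continues with a jib of weight $w$. For large $i$ this jib is eternal, which contradicts the maximality of $L$.
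\end{proof}

\begin{lem}[Calls]\label{calls}
Let $P$ be a position of the order, freeness or subvariety quest. If the rules with the shifted parameter win on all positions of smaller grade, then the rule wins on $P$.
\end{lem}

\begin{proof}
All calls are stable and are won. So it suffices to see that the function governing the calls cannot drop infinitely often.

In Rule~\ref{r:order}, cover $\sing G$ by finitely many zooms with coefficient ideals. Their controls do not change under blowup, so the finite values of $\nu$ have a common denominator throughout the play. In Rule~\ref{r:sub}, multiplicities and ranks are bounded integers.

In Rule~\ref{r:free}, only the increase of $t$ in case~2 needs attention. Consider the moment when this case is first reached. As $G^+$ is tight, the set of jibs created after this moment is free for its transforms. So every point at which $E$ is not free for $G^+$ lies on a jib which was present at that moment. This bounds $t$.
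\end{proof}

\begin{lem}[Restart]\label{restart}
Let $P$ be a position of the tight or multiplicity quest. Suppose that the rules with the shifted parameter win on all positions of smaller grade. If $\theta_0$ is finite and non-empty, and no jib of $P$ has weight greater than $\max\theta_0$, then Rule~\ref{r:restart} wins on $P$.
\end{lem}

\begin{proof}
By Lemma~\ref{height}, the least threshold $T$ never decreases. It has finitely many possible values. We show that it cannot stay constant forever.

\emph{Case 1 does not last.} The set of all jibs created during the play is free at all singular points. If $T=\max\theta_0$, it contains $E_{>T}$, so case~1 does not occur. For smaller $T$, the heights on $U$ are bounded by $\max\theta_0$.

Let $h$ be the height on $\Sigma$. Then $\hg\ge h$ on $Y_1$, so all points above the center have height greater than $h$. Hence the next set $\Sigma$ is the present one with the center removed, unless that is empty. By $(*)$, the next $Y_1$ is the strict transform of the present one, until $Y_1$ itself is the center. So Dido follows a play of the subvariety quest, which is finite. At its end, the least codimension of $\Sigma$ has increased. After finitely many repetitions $\Sigma$ is exhausted, and $h$ increases. As $h$ is bounded, we reach case~2, a larger $T$, or the end of the play.

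\emph{Case 2 does not last.} Here $Y_1$ is legal on $W^\circ$. By $(*)$, until it is legal everywhere, the centers lie in $X\setminus U$. Such blowups change nothing near $U$. By Lemma~\ref{height}, they create no singular points of threshold $T$. So Dido again follows a play of the subvariety quest, which ends with the blowup of the strict transform of $Y_1$.

Over $W^\circ$, the total effect is one move of $\mathcal R_T$. If the least threshold is still $T$, then near the new set $U$ the position is an open part of the result of this move. It is $T$-ripe, so we remain in case~2. The rule $\mathcal R_T$ wins on the position with which case~2 began, restricted to $W^\circ$, since its calls are stable and have smaller grade. By Lemma~\ref{open}, there can be only finitely many such repetitions.
\end{proof}

In Lemma~\ref{restart} the thresholds depend on the position. It remains to choose them once and for all.

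\begin{thm}\label{generic}
There is a parameter $\theta$ for which the rules win on all positions of the six quests, over all algebraically closed fields of characteristic zero.
\end{thm}

\begin{proof}
Every construction above commutes with extensions and isomorphisms of algebraically closed fields. Every position is defined over an algebraically closed subfield of finite transcendence degree. So it suffices to work over one countable algebraically closed field of infinite transcendence degree. Over this field there are only countably many positions up to isomorphism.

The parameters form the compact space $\Theta=\{0,1\}^{\mathbb N\times\mathbb N}$. Let $\Theta_P$ be the set of parameters for which the rule wins on $P$. Each move involves finitely many calls, and each of these consults one set $\theta_j$ only below the largest height present. So a finite play depends on finitely many entries of $\theta$, and $\Theta_P$ is open.

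We show that $\Theta_P$ is dense. For the endgame, $\Theta_P=\Theta$ by Lemma~\ref{endgame}. For the other quests we use induction on the grade. Prescribe finitely many entries of $\theta$. By induction and Baire's theorem, we can choose $(\theta_1,\theta_2,\dots)$ with the prescribed entries so that the rules with this parameter win on all positions of smaller grade. Then choose a finite non-empty $\theta_0$ with the prescribed entries, whose maximum is at least as large as all weights in $P$. By Lemmas~\ref{calls} and~\ref{restart}, $\theta\in\Theta_P$.

By Baire's theorem again, the intersection of all $\Theta_P$ is not empty.
\end{proof}

Fix such a parameter for each version of the game. It suffices to prove the main theorems over algebraically closed fields. Indeed, the centers constructed over $\bar k$ are Galois invariant, so they descend to $k$.

\begin{proof}[Proof of Theorem~\ref{A}]
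Use version~A with the clock $I=\OO_W(-E)$. Its transform is the ideal of $\pi^*E+F$. The only difficulty is that components of $E$ of equal multiplicity may meet.

Call a component through $p$ \emph{tied} if another component through $p$ has the same multiplicity. Let $\varphi(p)$ be the number of tied components, for $p\in\sing G$. Near a point $p$ where $\varphi$ is maximal, call the order quest for
\[\Big(G+\sum_{H\ \text{tied at }p}(I_H,1),\ 0\Big),\]
taking the other components through $p$ as jibs. Its singular locus is the maximum locus of $\varphi$. A legal center in it lies in all tied components, so it is transversal to $E$. The new divisor is heavier than the tied components, and differs in weight from the other components it meets. So it is never tied, and the call is stable. By Theorem~\ref{generic}, the maximum of $\varphi$ keeps dropping until $\sing G$ is empty. The first assertion of the theorem is \eqref{loc}.
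\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Use version~B with the given ideal as the clock. For $w\ge1$, let $D_w$ be the union of the prime divisors along which $I$ has order $w$. Let $t\ge0$ be the least integer such that the $D_w$ with $w>t$ are smooth and their union $E$ has simple normal crossings. Then $(W,I,E)$ is a habitat, determined by $I$ alone.

If $t>0$, then $D_t$ is singular or not transversal to $E$. Take the center which Rule~\ref{r:sub} assigns to $Y=D_t$. Case~1 or~2 of that rule applies, so the center lies in the locus where $D_t$ is singular or not transversal. There $I$ is not final, and $\varepsilon=0$. So the new clock is the total transform, and the new jibs have weight greater than $t$. Hence $t$ does not increase. As long as it stays the same, the new $E$ and $D_t$ are the transforms of the old ones. By Theorem~\ref{generic}, $D_t$ eventually becomes smooth and transversal, and then $t$ drops.

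If $t=0$, write $I=R\cdot\prod I_{D_w}^w$, where $R$ vanishes only in codimension at least two. If $R$ is trivial, $I$ is final. Otherwise, let $o$ be the maximal order of $R$, and call the order quest for $((R,o),0)$. The center lies in the locus where $I$ is not principal, so again $\varepsilon=0$, and $t$ remains $0$. The new $R$ is $I_F^{-o}R\OO_{W'}$, of order at most $o$. So the call is stable, and $o$ eventually drops to zero.

A smooth morphism whose image meets the center preserves $t$, and for $t=0$ also $o$. This gives the first assertion. Every exceptional divisor has weight greater than $t$ when it is created, so it belongs to $E$ from then on. This gives the normal crossings and the transversality.
\end{proof}

We close by showing that Dido cannot forget more, and cannot stop earlier. The two examples are classical, cf.\ \cite{Ko,ATW}.

\begin{prop}\label{sharp}
Theorem~\ref{A} becomes false if $\pi^*E+F$ is replaced by its reduction. Theorem~\ref{B} becomes false if the final ideals are replaced by a strictly larger class of ideals of simple normal crossings divisors which is stable under smooth pullback.
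\end{prop}

\begin{proof}
Take $W=\mathbb A^4$, $E=\{yzt=0\}$ and $G=((x^2-yzt),2)$. The singular locus consists of the $y$-, $z$- and $t$-axes. The position is preserved by the permutations of $y,z,t$ and by the scalings $(abc\,x,a^2y,b^2z,c^2t)$. So the only possible smooth center is the origin. With the reduced divisor, the $y$-chart of its blowup is isomorphic to the initial position. By the argument of Lemma~\ref{open}, the play is infinite.

A larger class would contain an ideal with two crossing components of the same multiplicity $a$. Consider $I=(x^2-y^2z)^a$ on $\mathbb A^3$. The surface $x^2=y^2z$ is irreducible and singular along the $z$-axis. So some center in its resolution contains a hitherto unmodified point of this axis with $z\ne0$. That point and a general point of the crossing have a common smooth neighborhood on which the two ideals agree. On it the ideal belongs to the class, and yet functoriality assigns it a non-empty center. This is a contradiction.
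\end{proof}

\begin{thebibliography}{99}

\bibitem{ABQTW} D.~Abramovich, A.~Belotto da Silva, M.~H.~Quek, M.~Temkin, and J.~W\l odarczyk. Logarithmic resolution of singularities in characteristic 0 using weighted blow-ups. arXiv:2503.13341.

\bibitem{AT} D.~Abramovich and M.~Temkin. Partial desingularization up to normal-crossings in characteristic 0 and 2. arXiv:2602.15612.

\bibitem{ATW} D.~Abramovich, M.~Temkin, and J.~W\l odarczyk. Functorial embedded resolution via weighted blowings up. {\em Algebra Number Theory}, 18, 2024. arXiv:1906.07106.

\bibitem{BDMV} E.~Bierstone, S.~Da Silva, P.~Milman, and F.~Vera Pacheco. Desingularization by blowings-up avoiding simple normal crossings. arXiv:1206.5316.

\bibitem{BM1} E.~Bierstone and P.~Milman. Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant. {\em Invent. Math.}, 128:207--302, 1997.

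\bibitem{BM2} E.~Bierstone and P.~Milman. Functoriality in resolution of singularities. {\em Publ. Res. Inst. Math. Sci.}, 44:609--639, 2008.

\bibitem{BM3} E.~Bierstone and P.~Milman. Resolution except for minimal singularities I. arXiv:1107.5595.

\bibitem{Br} M.~J.-L.~Brais. Streamlining resolution of singularities with weighted blow-ups. arXiv:2512.01859.

\bibitem{CJS} V.~Cossart, U.~Jannsen, and S.~Saito. {\em Desingularization: Invariants and Strategy}. Lecture Notes in Math., vol.~2270. Springer, 2020.

\bibitem{EH} S.~Encinas and H.~Hauser. Strong resolution of singularities in characteristic zero. {\em Comment. Math. Helv.}, 77:821--845, 2002.

\bibitem{HS} H.~Hauser and J.~Schicho. A game for the resolution of singularities. arXiv:1010.0163.

\bibitem{Hi} H.~Hironaka. Resolution of singularities of an algebraic variety over a field of characteristic zero. {\em Ann. Math.}, 79:109--326, 1964.

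\bibitem{HuS} C.~Huneke and I.~Swanson. {\em Integral Closure of Ideals, Rings, and Modules}. Cambridge University Press, 2006.

\bibitem{Ko} J.~Koll\'ar. {\em Lectures on Resolution of Singularities}. Princeton University Press, 2007.

\bibitem{McQ} M.~McQuillan. Very functorial, very fast, and very easy resolution of singularities. {\em Geom. Funct. Anal.}, 30, 2020.

\bibitem{Sch} J.~Schicho. A simplified game for resolution of singularities. arXiv:1401.7759.

\bibitem{Sz} E.~Szab\'o. Divisorial log terminal singularities. {\em J. Math. Sci. Univ. Tokyo}, 1:631--639, 1994.

\bibitem{Te} M.~Temkin. Relative and logarithmic resolution of singularities. arXiv:2303.00407.

\bibitem{V1} O.~Villamayor. Constructiveness of Hironaka's resolution. {\em Ann. Sci. \'Ecole Norm. Sup.}, 22:1--32, 1989.

\bibitem{V2} O.~Villamayor. Equimultiplicity, algebraic elimination, and blowing-up. arXiv:1312.7836.

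\bibitem{Wl} J.~W\l odarczyk. Simple Hironaka resolution in characteristic zero. {\em J. Amer. Math. Soc.}, 18:779--822, 2005.

\bibitem{ZS} O.~Zariski and P.~Samuel. {\em Commutative Algebra}, vol.~II. Van Nostrand, 1960.

\end{thebibliography}
\end{document}
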